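\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defa}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}_g}
\newcommand{\Pg}{\mathbb{P}_g}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cv}{\mathbf{c}}
\newcommand{\av}[1]{\langle #1\rangle_g}
\DeclareMathOperator{\tr}{tr}

\title[Extrapolation in the genus and spectral gaps]{Extrapolation in the genus and the spectral gap of random hyperbolic surfaces}
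\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Anantharaman and Monk that a Weil--Petersson random hyperbolic surface of genus $g$ has spectral gap at least $1/4-\epsilon$ with probability tending to one. The known proofs need either the structure of every coefficient in the large-genus expansion of the trace formula, or remainder bounds which are uniform in the order of the expansion. We need neither. An expansion of fixed order with a crude remainder suffices, provided it is evaluated at a few genera much smaller than $g$.

In a separate last section, we give short proofs of the sharp expansion of volume functions and of their Friedman--Ramanujan property in Euler characteristic $-1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this article is to prove, in a few pages, that typical hyperbolic surfaces of large genus have a nearly optimal spectral gap. We start from the Selberg trace formula, Mirzakhani's integration formula and the published fixed-order expansions of Weil--Petersson volumes.

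\subsection{The spectral gap of a random surface}

Let $\cM_g$ be the moduli space of closed hyperbolic surfaces of genus $g$. We write $\Pg$ for its Weil--Petersson probability measure, $\E$ for the expectation, and $0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots$ for the Laplace eigenvalues of $X\in\cM_g$.

Huber \cite{Hub} showed that $\lambda_1\leq 1/4+o(1)$ as $g\to\infty$, and Hide and Magee \cite{HM} constructed surfaces approaching this bound. For random surfaces, Mirzakhani \cite{Mir13} obtained a uniform gap, which Wu--Xue \cite{WX} and Lipnowski--Wright \cite{LW} raised to $3/16-\epsilon$. The optimal result is due to Anantharaman and Monk. It is Theorem~1.1 of \cite{AM1}, and its proof is completed in \cite{AM2}. We prove it in the following form.

\begin{thm}\label{t:gap}
For any $\epsilon,\eta>0$, as $g\to\infty$,
\[
\E\Big[\#\Big\{j\geq1:\lambda_j\leq\frac14-\epsilon\Big\}\Big]=\cO_{\epsilon,\eta}\big(g^{-1+\eta}\big).
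\]
In particular, $\Pg(\lambda_1\geq1/4-\epsilon)\to1$.
\end{thm}

\subsection{Earlier proofs}

Let $\cG(X)$ be the set of primitive oriented closed geodesics of $X$. The trace formula leads to the averages
\[
\av{F}:=\E\Big[\sum_{\gamma\in\cG(X)}F(\ell(\gamma))\Big],
\]
where $F$ is supported in $(0,L]$ and $L$ is a large multiple of $\log g$. These averages can be expanded in powers of $1/g$. The difficulty is that the obvious bounds on the coefficients are exponential in $L$, hence are large powers of $g$. Two ways of overcoming it are known; both are surveyed in \cite{Pet}.

Anantharaman and Monk \cite{AM1,AM2} prove that the coefficients attached to each topological type of geodesic are Friedman--Ramanujan functions, which produces cancellations. As in Friedman's work on graphs \cite{Fri}, they must also discard tangled surfaces \cite{AMM}.

Hide, Macera and Thomas \cite{HMT} use the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, as extended by Magee, Puder and van Handel \cite{MPH}. Their order of expansion $q$ grows with $L$, and they need a remainder of size $(cq)^{cq}g^{-q}$. The hardest part of their work is to rerun the induction of Mirzakhani and Zograf with this precision. In return they obtain $\lambda_1\geq1/4-\cO(g^{-c})$, a refinement which we do not recover. The recent extensions to surfaces with cusps \cite{HHMTWZ,Hua} rely on the same uniform estimates.

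\subsection{Extrapolation from smaller genera}

Our argument is a form of the polynomial method in which the order of the expansion stays fixed. In Section~\ref{s:crude} we show that, for each $N$,
\begin{equation}\label{e:idea}
\av{F}=\sum_{k<N}\frac{\mu_k(F)}{g^k}+\cO_N\Big(\frac{e^{5L}}{g^N}\Big)
\end{equation}
for suitably normalised $F$. We have no control on the dependence of the constant on $N$, and we compute no coefficient other than $\mu_0$.

The point is that \eqref{e:idea} is already accurate in genus $G\approx e^{5L/N}$. When $N$ is large, this is a small power of the genus we care about. We choose a test function which is bounded on the whole spectrum, so that the spectral side of the trace formula bounds the average by a multiple of the genus. Using this bound in the genera $G,2G,\dots,NG$ gives $\mu_k(F)=\cO_N(G^{k+1})$. Hence $\av{F}=\mu_0(F)+\cO_N(G^2/g)$, and Theorem~\ref{t:gap} follows. This is carried out in Section~\ref{s:gap}.

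\begin{rem}
What is new here is that a fixed order suffices. The other ideas have the following sources.
\begin{itemize}
\item Bounding the coefficients of an expansion through a spectral bound at other values of the large parameter is the principle of \cite{CGTV,MPH}. At fixed order it reduces to Richardson extrapolation.
\item Polynomials in one fixed spectral multiplier are the test functions of \cite{HMT}. A polynomial of degree about $\log g$ which is exponentially small on the spectrum above $1/4$ is used in \cite{Hua}.
\item The cancellation between $\mu_0$ and the eigenvalue $0$ comes from \cite{WX,LW}.
\item The expansion \eqref{e:idea} is a crude version of \cite[Theorem~6.3]{AM1}. We prove it from scratch, using the surface filled by a geodesic as in \cite{MP,WX,LW,AM1}. The passage to a subsurface of prescribed Euler characteristic follows \cite{AM1,AMM}, and the absorption of small complementary components also appears in \cite[Lemma~2.9]{HHMTWZ}.
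\end{itemize}
\end{rem}

\subsection{Volume functions}

The article \cite{AM1} establishes two theorems on volume functions as steps towards Theorem~\ref{t:gap}. We do not need them. As they are of independent interest, we give short proofs of both in Section~\ref{s:volume}, where they are stated as Theorems~\ref{t:exp} and~\ref{t:FR}. None of our proofs uses a result of \cite{AM1,AM2,HMT}.

\section{Preliminaries}

\subsection{Notations}

We write $A=\cO_\alpha(B)$ if $|A|\leq CB$ with $C$ depending only on $\alpha$. Surfaces are oriented. A surface $S$ of genus $q$ with $n$ boundary components has \emph{signature} $(q,n)$, and we put $\chi(S):=2q-2+n$. For $\x\in\R_{>0}^n$, we let $|\x|:=x_1+\dots+x_n$.

A \emph{test function} is a measurable $F:(0,\infty)\to\R$ with bounded support such that
\[
\|F\|:=\sup_{\ell>0}\ \min(\ell,1)\,|F(\ell)|<\infty .
\]

\subsection{Closed geodesics}

If $Z$ is a compact hyperbolic surface, closed or with geodesic boundary, then
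\begin{equation}\label{e:count}
\#\{\gamma\in\cG(Z):\ell(\gamma)\leq L\}=\cO(\chi(Z)\,e^L).
\end{equation}
For closed surfaces this is \cite[Theorem~4.1.6 and Lemma~6.6.4]{Bus}, and the other case follows by doubling. Non-simple elements of $\cG(Z)$ have length at least $1$ \cite[\S4.2]{Bus}.

We also use the following standard fact. If $Z\subset X$ is a subsurface with geodesic boundary, a closed geodesic homotopic to a curve of $Z$ lies in $Z$, and the homotopy can be performed in $Z$.

\subsection{The Selberg trace formula}

Write $\lambda_j=\frac14+r_j^2$ with $r_j\in\R\cup i[0,\frac12]$. Let $h$ be smooth, even, real and supported in $[-L,L]$, and let $\hat h(r):=\int_\R h(\ell)e^{-ir\ell}\d\ell$. The expectation of the trace formula \cite{Sel} reads
\begin{equation}\label{e:selberg}
\E\Big[\sum_{j\geq0}\hat h(r_j)\Big]=(g-1)\int_\R\hat h(r)\,r\tanh(\pi r)\d r+\av{F_h},
\qquad F_h(\ell):=\sum_{k\geq1}\frac{\ell\,h(k\ell)}{2\sinh(k\ell/2)}.
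\end{equation}
The last sum has at most $L/\ell$ non-zero terms, each bounded by $\|h\|_\infty$. Therefore
\begin{equation}\label{e:normF}
\|F_h\|\leq L\|h\|_\infty .
\end{equation}

\subsection{Mirzakhani's integration formula}

Let $\cM_{g,n}(\x)$ be the moduli space of hyperbolic surfaces of signature $(g,n)$ with boundary lengths $\x$. Its Weil--Petersson volume, in the orbifold convention, is denoted by $V_{g,n}(\x)$. We put $V_{g,n}:=V_{g,n}(0)$ and $V_g:=V_{g,0}$. We use two instances of the integration formula of \cite[\S7]{Mir07}. The first is
\begin{equation}\label{e:simple}
\E\Big[\sum_{\gamma\text{ simple}}F(\ell(\gamma))\Big]
=\frac1{V_g}\int_0^\infty F(\ell)\Big(V_{g-1,2}(\ell,\ell)+\sum_{i=1}^{g-1}V_{i,1}(\ell)V_{g-i,1}(\ell)\Big)\ell\d\ell .
\end{equation}

\begin{defa}
A \emph{piece} of $X\in\cM_g$ is a compact connected subsurface with non-empty geodesic boundary and connected complement.
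\end{defa}

The second instance concerns a function $\Phi$ of the isometry class of a piece. Summing over the pieces $Z$ of signature $(q,n)$,
\begin{equation}\label{e:pieces}
\E\Big[\sum_Z\Phi(Z)\Big]=\frac1{n!}\int_{\R_{>0}^n}\Big(\int_{\cM_{q,n}(\x)}\Phi\Big)\frac{V_{g-q-n+1,n}(\x)}{V_g}\,x_1\cdots x_n\d\x .
\end{equation}
Indeed, once their boundary is numbered, these pieces form one orbit of the mapping class group. A pair $(X,Z)$ is then described by $\x$, by $Z$, by its complement and by twists in $\prod_i\R/x_i\Z$. The Weil--Petersson measure is the product measure in these parameters.

\subsection{Weil--Petersson volumes}

We quote three published results.
\begin{itemize}
\item[(V1)] $V_{g,n}(\x)$ is a polynomial in $x_1^2,\dots,x_n^2$, and $V_{g,n}(\x)\leq e^{|\x|/2}V_{g,n}$. See \cite{Mir07} and \cite[Lemma~3.2]{Mir13}.
\item[(V2)] \cite[Theorem~1.2]{MZ} For $n\geq0$ there are numbers $c_{k,n}$, with $c_{0,n}>0$, such that for every $N\geq1$, as $g\to\infty$,
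\[
V_{g,n}=\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt g}\Big(\sum_{k<N}\frac{c_{k,n}}{g^k}+\cO_{N,n}(g^{-N})\Big).
\]
\item[(V3)] \cite[Corollary~1.4]{AM22} For $n\geq1$ there are functions $v_{k,n}$ such that, for all $N,g\geq1$ and all $\x$,
\[
\frac{V_{g,n}(\x)}{V_{g,n}}=\sum_{k<N}\frac{v_{k,n}(\x)}{g^k}+\cO_{N,n}\Big(\frac{(1+|\x|)^{3N}e^{|\x|/2}}{g^N}\Big).
\]
Here $v_{0,n}(\x)=\prod_i\frac{2}{x_i}\sinh(x_i/2)$ (see also \cite[Proposition~3.1]{MP}). Each function $x_1\cdots x_nv_{k,n}(\x)$ is a linear combination of products $\prod_iw_i(x_i)$ of \emph{elementary weights}, by which we mean the functions $x^{2m+1}$, $x^{2m+1}\cosh(x/2)$ and $x^{2m}\sinh(x/2)$ for integers $m\geq0$.
\end{itemize}

They have two immediate consequences. First, fix $(q,n)$ with $n\geq1$ and $\chi:=2q-2+n\geq0$. We multiply (V2) and (V3) in genus $g-q-n+1\geq1$, divide by $V_g$, and re-expand in powers of $1/g$. This gives
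\begin{equation}\label{e:ratio}
\frac{V_{g-q-n+1,n}(\x)}{V_g}=\sum_{\chi\leq k<N}\frac{v_k^{q,n}(\x)}{g^k}+\cO_{N,q,n}\Big(\frac{e^{|\x|}}{g^N}\Big),
\end{equation}
where $v_k^{q,n}$ is a linear combination of the $v_{j,n}$, and $v_0^{0,2}=v_{0,2}$.

Second, fix $n,M\geq1$ and write $\chi_i:=2g_i-2+n$. Then
\begin{equation}\label{e:tail}
\sum_{\substack{g_1,g_2\,:\ \chi_1+\chi_2=2g-2\\ \chi_1,\chi_2\geq M}}\frac{V_{g_1,n}V_{g_2,n}}{V_g}=\cO_{n,M}(g^{-M}).
\end{equation}
Indeed, by (V2), $V_{g_i,n}$ is comparable to $(4\pi^2)^{\chi_i}\chi_i!\,\chi_i^{-3/2}$, and likewise for $V_g$. Each term is thus $\cO_n\big(\binom{2g-2}{\chi_1}^{-1}\min(\chi_1,\chi_2)^{-3/2}\big)$, and the binomial coefficient is at least $\binom{2g-2}{M}$.

\section{A crude expansion of the average over all geodesics}\label{s:crude}

This section is devoted to the following statement. The value of the exponent $5$ is irrelevant; what matters is that it does not depend on $N$.

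\begin{prp}\label{p:crude}
There are signed measures $(\mu_k)_{k\geq0}$, defined on bounded subsets of $(0,\infty)$, with the following property. For any $N\geq1$, $g\geq g_N:=(N+3)^2$, $L\geq1$ and any test function $F$ supported in $(0,L]$,
\[
\av{F}=\sum_{k<N}\frac{\mu_k(F)}{g^k}+\cO_N\Big(\frac{e^{5L}\|F\|}{g^N}\Big).
\]
Moreover, $\mu_0$ has density $\frac4\ell\sinh^2(\ell/2)$.
\end{prp}

We shall attach a piece of bounded topology to each non-simple geodesic. This is possible unless $X$ contains one of the following unlikely objects.

\subsection{Bottlenecks}

Fix an integer $M\geq1$, a length $L\geq1$ and a genus $g\geq(M+2)^2$.

\begin{defa}
A \emph{bottleneck} is a piece $Z$ with at most $M+2$ boundary components, such that $\ell(\partial Z)\leq2L$ and $M\leq\chi(Z)\leq2g-2-M$.
\end{defa}

By \eqref{e:pieces}, (V1) and \eqref{e:tail}, the expected number of bottlenecks is at most
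\begin{equation}\label{e:bottle}
\cO_M(g^{-M})\sum_{n=1}^{M+2}\int_{|\x|\leq2L}e^{|\x|}\,x_1\cdots x_n\d\x=\cO_M\big(e^{3L}g^{-M}\big).
\end{equation}

\subsection{The piece spanned by a geodesic}

We view a non-simple $\gamma\in\cG(X)$ as a graph, with a vertex at each self-intersection point. For a connected subgraph $\Gamma$, let $S(\Gamma)$ be the union of a thin regular neighbourhood of $\Gamma$ and of those components of its complement which are discs. As the neighbourhood shrinks, the length of its boundary tends to $2\ell(\Gamma)\leq2\ell(\gamma)$.

\begin{defa}
A non-simple $\gamma\in\cG(X)$ \emph{spans} a piece $Z$ if $\gamma\subset Z$ and each component of $\partial Z$ is homotopic in $Z$ to a boundary curve of a thin regular neighbourhood of $\gamma$.
\end{defa}

This property depends only on the pair $(Z,\gamma)$, and it implies $\ell(\partial Z)\leq2\ell(\gamma)$.

\begin{lem}\label{l:span}
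A non-simple $\gamma\in\cG(X)$ of length at most $L$ spans at most one piece with $\chi<M$. If $X$ has no bottleneck, it spans exactly one.
\end{lem}

\begin{proof}
Suppose that $\gamma$ spans two such pieces $Z$ and $Z'$. Each component of $\partial Z'$ is homotopic to a curve close to $\gamma$, so it lies in $Z$. The connected set $X\setminus Z$ therefore misses $\partial Z'$. It meets $X\setminus Z'$, because both sets have more than half the area of $X$. Hence $X\setminus Z\subset X\setminus Z'$, and $Z=Z'$ by symmetry.

We turn to existence. We have $\chi(S(\gamma))\geq1$, since a primitive loop in an annulus is homotopic to a simple one. If $\chi(S(\gamma))\leq M$, put $\Gamma:=\gamma$. Otherwise, build $\gamma$ from a spanning tree by adding its other edges one at a time. For each intermediate graph $\Gamma$,
\[
\chi(S(\Gamma))=\#\{\text{edges}\}-\#\{\text{vertices}\}-\#\{\text{complementary discs}\}.
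\]
The number of discs never decreases, because an edge drawn across a disc cuts it into two discs. So $\chi(S(\Gamma))$ starts from $-1$ and increases by at most $1$ at each step. We stop when it equals $M$.

In both cases $1\leq\chi(S(\Gamma))\leq M$, so $S(\Gamma)$ has at most $M+2$ boundary curves. Its complement thus has a component $W$ with
\[
\chi(W)\geq\frac{2g-2-M}{M+2}\geq M .
\]
The other components are attached to $S(\Gamma)$ and are not discs. Hence $X\setminus W$ is connected, and $\chi(X\setminus W)\geq\chi(S(\Gamma))\geq1$. As neither $W$ nor $X\setminus W$ is a disc or an annulus, the curves of $\partial W$ are non-contractible and pairwise non-homotopic. An isotopy which makes them geodesic carries $X\setminus W$ to a piece $Z$ with $\ell(\partial Z)\leq2L$.

If $\chi(Z)\geq M$, then $Z$ is a bottleneck. If $\chi(Z)<M$, then $\chi(S(\Gamma))<M$, so $\Gamma=\gamma$. In that case $\gamma$ is homotopic to a curve of $Z$, so it lies in $Z$, and it spans $Z$ by construction.
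\end{proof}

\subsection{Proof of Proposition~\ref{p:crude}}

We take $M:=N+1$.

\emph{Simple geodesics.} We use \eqref{e:simple}, where $\ell|F(\ell)|\leq L\|F\|$. After division by $V_g$, the terms with $2\min(i,g-i)-1\geq M$ add up to $\cO_N(e^\ell g^{-M})$, by (V1) and \eqref{e:tail}. We expand each of the $\cO_N(1)$ other terms by \eqref{e:ratio}, with an error $\cO_N(e^{2\ell}g^{-N})$. After integration the total error is $\cO_N(L^2e^{2L}\|F\|g^{-N})$. Only $V_{g-1,2}(\ell,\ell)$ contributes at order zero, and it gives the stated density.

\emph{Non-simple geodesics.} For a piece $Z$, let
\[
\Phi(Z):=\sum_{\gamma\text{ spans }Z}F(\ell(\gamma)).
\]
By Lemma~\ref{l:span}, $\sum_{\chi(Z)<M}\Phi(Z)$ is a sub-sum of the sum of $F(\ell(\gamma))$ over non-simple geodesics, and it is the whole sum if $X$ has no bottleneck. By \eqref{e:count} and \eqref{e:bottle}, the two expectations differ by
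\[
\cO_N\big(ge^L\|F\|\cdot e^{3L}g^{-M}\big)=\cO_N\big(e^{4L}\|F\|g^{-N}\big).
\]

There are $\cO_N(1)$ signatures $(q,n)$ with $\chi<M$, and we apply \eqref{e:pieces} to each of them. The inner integral does not depend on $g$, and it vanishes unless $|\x|\leq2L$. By \eqref{e:count} and (V1), it is $\cO_N(e^{2L}\|F\|)$. Inserting \eqref{e:ratio} therefore produces an error
\[
\cO_N\big(e^{2L}\|F\|\cdot e^{2L}g^{-N}\cdot(2L)^{2n}\big)=\cO_N\big(e^{5L}\|F\|g^{-N}\big).
\]
The resulting contribution to $\mu_k(F)$ is
\begin{equation}\label{e:coeff}
\sum_{\substack{q\geq0,\ n\geq1\\1\leq2q-2+n\leq k}}\frac1{n!}\int_{\R_{>0}^n}\Big(\int_{\cM_{q,n}(\x)}\Phi\Big)v_k^{q,n}(\x)\,x_1\cdots x_n\d\x .
\end{equation}
It vanishes for $k=0$. Like the contribution of simple geodesics, it depends neither on $N$ nor on $L$. \qed

\section{The spectral gap}\label{s:gap}

We now deduce Theorem~\ref{t:gap} from Proposition~\ref{p:crude}.

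\subsection{Extrapolation}

\begin{lem}\label{l:extra}
Let $N,G\geq1$ be integers and let $B>0$. Suppose that real numbers $(u_g)_{g\geq G}$ and $(m_k)_{0\leq k<N}$ satisfy, for all integers $g\geq G$,
\[
|u_g|\leq Bg\qquad\text{and}\qquad\Big|u_g-\sum_{k<N}\frac{m_k}{g^k}\Big|\leq B\Big(\frac Gg\Big)^N.
\]
Then $m_k=\cO_N(BG^{k+1})$. Moreover, for $1\leq K\leq N$ and $g\geq G$,
\begin{equation}\label{e:extra}
u_g=\sum_{k<K}\frac{m_k}{g^k}+\cO_N\Big(\frac{BG^{K+1}}{g^K}\Big).
\end{equation}
\end{lem}

\begin{proof}
Take $g=G,2G,\dots,NG$. The polynomial $\sum_{k<N}m_kG^{-k}t^k$ is then seen to be bounded by $2NBG$ at the $N$ points $t=1,\frac12,\dots,\frac1N$. By Lagrange interpolation, its coefficients are $\cO_N(BG)$. Thus $m_kg^{-k}=\cO_N(BG(G/g)^k)$, and \eqref{e:extra} follows because $G/g\leq1$.
\end{proof}

\subsection{Choice of the test function}

Fix $\epsilon\in(0,\frac14)$. In the rest of this section, implied constants may depend on $\epsilon$, but never on $g$ or $L$.

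Let $\psi:=\psi_0*\psi_0$, where $\psi_0\geq0$ is smooth, even, supported in $[-\frac12,\frac12]$, and normalised so that $\hat\psi(i/2)=1$. On $\R$ we have $0\leq\hat\psi\leq\hat\psi(0)$. The function $t\mapsto\hat\psi(it)=\int\psi(\ell)\cosh(t\ell)\d\ell$ increases strictly from $\hat\psi(0)$ to $1$ on $[0,\frac12]$. We put
\[
p_0:=\hat\psi(0),\qquad p_1:=\hat\psi(i\sqrt\epsilon),\qquad\theta:=\frac{p_0+p_1}2,\qquad\kappa:=\frac{(p_1-p_0)^2}4>0 .
\]

\begin{lem}\label{l:test}
For every integer $L\geq1$, there is a smooth, even, real function $h_L$ supported in $[-L,L]$ such that:
\begin{enumerate}
\item[(a)] $\hat h_L(i/2)=1$, and $0\leq\hat h_L\leq\hat\psi/\theta$ on $\R\cup i[0,\frac12]$;
\item[(b)] $\hat h_L(it)\geq1-e^{-2\kappa}$ for $\sqrt\epsilon\leq t\leq\frac12$;
\item[(c)] $\int_\R(1+|r|)\,\hat h_L(r)\d r=\cO(e^{-\kappa L})$, and hence $\|h_L\|_\infty=\cO(e^{-\kappa L})$.
\end{enumerate}
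\end{lem}

\begin{proof}
Consider the Bernstein polynomial
\[
P_L(p):=\sum_{\theta L\leq k\leq L}\binom Lkp^k(1-p)^{L-k}.
\]
It has degree at most $L$ and no constant term. So $P_L\circ\hat\psi$ is the Fourier transform of a linear combination $h_L$ of the convolution powers $\psi^{*k}$, $1\leq k\leq L$.

For $p\in[0,1]$, $P_L(p)$ is the probability that a binomial variable with parameters $(L,p)$ is at least $\theta L$. Thus $P_L(1)=1$, and $0\leq P_L(p)\leq p/\theta$ by Markov's inequality. This is (a). Hoeffding's inequality \cite{Hoe} gives $P_L(p)\geq1-e^{-2\kappa L}$ for $p\geq p_1$, which implies (b). It also gives $P_L(p)\leq e^{-2\kappa L}$ for $p\leq p_0$. Taking the geometric mean of the two upper bounds, we get $\hat h_L\leq\theta^{-1/2}e^{-\kappa L}|\hat\psi_0|$ on $\R$. As $\hat\psi_0$ decreases rapidly, (c) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{t:gap}}

We may assume that $\eta<1$. Fix an integer $N\geq20/(\kappa\eta)$, and write $F_L:=F_{h_L}$. By \eqref{e:normF} and (c), $\|F_L\|=\cO(1)$. By \eqref{e:selberg} and (c),
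\begin{equation}\label{e:trace}
\E\Big[\sum_{j\geq0}\hat h_L(r_j)\Big]=\av{F_L}+\cO(ge^{-\kappa L}).
\end{equation}

\emph{Step 1: a bound uniform in $L$.} By (a), the left side of \eqref{e:trace} lies between $0$ and $\theta^{-1}\E[\sum_j\hat\psi(r_j)]$. Proposition~\ref{p:crude}, at order $1$ and for the length $1$, gives $\av{F_\psi}=\cO(1)$. So this expectation is $\cO(g)$, by \eqref{e:selberg}. Therefore
\begin{equation}\label{e:apriori}
\av{F_L}=\cO(g)\qquad\text{for all }L\geq1\text{ and }g\geq g_N .
\end{equation}

\emph{Step 2: the leading coefficient.} We have
\[
\mu_0(F_L)=\sum_{k\geq1}\int_0^{L/k}\frac{2\sinh^2(\ell/2)}{\sinh(k\ell/2)}\,h_L(k\ell)\d\ell .
\]
Since $\sinh(\ell/2)=\cosh(\ell/2)-e^{-\ell/2}$, the term $k=1$ equals $\hat h_L(i/2)+\cO(\|h_L\|_\infty)$. For $k\geq2$, convexity gives $\sinh(k\ell/2)\geq\frac k2\sinh\ell\geq k\sinh^2(\ell/2)$, so the $k$-th term is bounded by $2L\|h_L\|_\infty/k^2$. Hence
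\begin{equation}\label{e:lead}
\mu_0(F_L)=1+\cO(Le^{-\kappa L}).
\end{equation}

\emph{Step 3: extrapolation.} We keep $L$ fixed and let the genus vary. Put $G:=\max(g_N,\lceil e^{5L/N}\rceil)$. By \eqref{e:apriori} and Proposition~\ref{p:crude}, the numbers $u_g:=\av{F_L}$ and $m_k:=\mu_k(F_L)$ satisfy the hypotheses of Lemma~\ref{l:extra} with $B=\cO_N(1)$. Taking $K=1$, we get $\av{F_L}=\mu_0(F_L)+\cO_N(G^2/g)$ for $g\geq G$. We insert this and \eqref{e:lead} into \eqref{e:trace}, and subtract $\hat h_L(r_0)=1$. For all $L\geq1$ and $g\geq G$, this yields
\begin{equation}\label{e:final}
\E\Big[\sum_{j\geq1}\hat h_L(r_j)\Big]=\cO_N\Big((g+L)e^{-\kappa L}+\frac{G^2}g\Big).
\end{equation}

\emph{Step 4: conclusion.} Given a large $g$, choose $L:=\lceil\frac2\kappa\log g\rceil$. By the choice of $N$, $G=\cO_N(g^{\eta/2})$. So $g\geq G$, and the right side of \eqref{e:final} is $\cO_N(g^{-1+\eta})$. On the left side, all terms are non-negative by (a), and each eigenvalue $\lambda_j\leq\frac14-\epsilon$ contributes at least $1-e^{-2\kappa}$ by (b). \qed

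\begin{rem}
Tangles play no role, because $\hat h_L\leq1$ on the whole spectrum. A rare surface with a very small eigenvalue receives no exponential weight, and so need not be discarded.
\end{rem}

\section{Volume functions and the Friedman--Ramanujan property}\label{s:volume}

The proof of Theorem~\ref{t:gap} is complete. In this section we reprove the results of \cite{AM1} on volume functions.

A \emph{local type} $\T$ is given by a compact surface $S$ and a primitive loop $\cv$ which fills $S$. This means that, with $\cv$ in minimal position, $S\setminus\cv$ consists of discs and of annuli around the components of $\partial S$. A geodesic $\gamma$ has type $\T$ if an orientation-preserving homeomorphism $S(\gamma)\to S$ sends it to a loop homotopic to $\cv$. (If $\gamma$ is simple, $S(\gamma)$ is an annulus.) We write $\av{F}^\T$ for the average restricted to geodesics of type $\T$, and we allow $\T=\mathrm{all}$ for the unrestricted average.

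\subsection{The sharp expansion}

The next statement contains Theorems~5.15 and~6.3 of \cite{AM1}. There the exponent $1+\eta$ comes from a counting theorem of Wu and Xue. Here it comes from extrapolation.

\begin{thm}\label{t:exp}
The measure $F\mapsto\av{F}^\T$ has a locally integrable density $V_g^\T/V_g$. There are locally integrable functions $f_k^\T$ such that, for all $K\geq1$, $\eta>0$, $L\geq1$ and $g\geq2$,
\[
\int_0^L\Big|\frac{V_g^\T(\ell)}{V_g}-\sum_{k<K}\frac{f_k^\T(\ell)}{g^k}\Big|\d\ell=\cO_{K,\eta}\Big(\frac{e^{(1+\eta)L}}{g^K}\Big).
\]
For a local type, $f_k^\T=0$ when $k<\chi(S)$.
\end{thm}

\begin{proof}
The type of a geodesic $\gamma$ spanning $Z$ depends only on $(Z,\gamma)$. So the proof of Proposition~\ref{p:crude} applies to $\av{F}^\T$, with the same constants, once $\Phi$ is restricted to geodesics of type $\T$. Call the coefficients $\mu_k^\T$. They vanish for $k<\chi(S)$, by \eqref{e:coeff} and because $\chi(Z)\geq\chi(S(\gamma))$.

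The length of a closed geodesic is a non-constant real-analytic function on Teichm\"uller space. Its critical set is therefore null, and so is the preimage of any null set. Hence the measures $\av{\cdot}^\T$ vanish on null sets, and so do the coefficients $\mu_k^\T$ of their expansion. This gives the densities $V_g^\T/V_g$ and $f_k^\T$.

Now let $|F|\leq1$ be supported in $(0,L]$. Choose $N\geq K$ with $5(K+1)\leq\eta N$, and put $G:=\max(g_N,\lceil e^{5L/N}\rceil)$. By \eqref{e:count}, Lemma~\ref{l:extra} applies to $u_g:=\av{F}^\T$ with $B=\cO_N(e^L)$. Its conclusion \eqref{e:extra} also holds for $2\leq g<G$, since $u_g$ and each $m_kg^{-k}$ with $k<K$ are then $\cO_N(BG(G/g)^K)$. As $G^{K+1}=\cO_N(e^{\eta L})$, it remains to take the supremum over $F$.
\end{proof}

\subsection{Surfaces of Euler characteristic $-1$}

The following is \cite[Theorem~8.1]{AM1}. It says that $f_k^\T$ is a Friedman--Ramanujan function in the weak sense, uniformly in $\T$.

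\begin{thm}\label{t:FR}
For every $k$ there is a constant $C_k$ with the following property. If $\T$ is a local type with $\chi(S)=1$, there is a polynomial $p$, of degree and coefficients bounded by $C_k$, such that for all $L\geq0$,
\[
\int_0^L|f_k^\T(\ell)-p(\ell)e^\ell|\d\ell\leq C_k(1+L)^{C_k}e^{L/2}.
\]
\end{thm}

We keep the division into cases of \cite[\S8]{AM1}, which is the content of the next two lemmas. The saving is in the level-set integrals, which become ordinary convolutions in the variables $u_i:=\cosh(x_i/2)$, where the $x_i$ are the boundary lengths of $S$. This substitution is used for the leading term of the figure-eight in \cite{HSWX}.

Below, $Y$ is a marked hyperbolic metric on $S$ with geodesic boundary, and $U_j$ is the Chebyshev polynomial defined by $U_j(\cosh t)=\sinh((j+1)t)/\sinh t$.

\begin{lem}\label{l:dicho}
Either $\ell_Y(\partial S)\leq\ell_Y(\cv)$ for all $Y$, or $S$ is a pair of pants and, for some $j\geq1$ and some numbering of $\partial S$,
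\begin{equation}\label{e:eight}
\cosh(\ell_Y(\cv)/2)=U_j(u_2)\,u_1+U_{j-1}(u_2)\,u_3\qquad\text{for all }Y.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\ell_Y(\partial S)>\ell_Y(\cv)$ for some $Y$, and make $\cv$ geodesic. Each annulus of $S\setminus\cv$ lies between a component of $\partial S$ and an edge path which is at least as long. So some edge of $\cv$ has an annulus on both sides. This gives a simple arc with ends on $\partial S$ which crosses $\cv$ exactly once. Such an arc does not separate, so it cuts $S$ into an annulus, with core $\beta$ say. If $\alpha$ is any simple loop crossing the arc once, then $\cv$ is homotopic, up to orientation, to $\alpha\beta^{-j}$ for some $j\in\Z$.

On a once-holed torus these loops are the images of $\alpha$ under Dehn twists, so they are simple and do not fill. Thus $S$ is a pair of pants, and we may take $\alpha$, $\beta$, $\alpha\beta$ to be its three boundary curves. Lift the holonomy to $\mathrm{SL}_2(\R)$ so that their traces are $2u_1$, $2u_2$ and $-2u_3$. By Cayley--Hamilton, $t_j:=\frac12\tr(\alpha\beta^{-j})$ satisfies $t_{j+1}=2u_2t_j-t_{j-1}$, with $t_0=u_1$ and $t_{-1}=-u_3$. So $t_j$ is the right side of \eqref{e:eight}. The values $j=0,-1$ give boundary curves. For $j\leq-2$, we replace $j$ by $-j-1$ and exchange $u_1$ and $u_3$, which only changes the sign of $t_j$.
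\end{proof}

\begin{lem}\label{l:torus}
Let $S$ be a once-holed torus. For each boundary length, the subset $\{\ell_Y(\cv)\leq L\}$ of Teichm\"uller space has Weil--Petersson area at most $2L^2$.
\end{lem}

\begin{proof}
Make $\cv$ geodesic for one fixed metric, and choose a spanning tree of its graph. The fundamental cycles are simple loops, and they generate $H_1(S)$ because $\cv$ fills. Once the tree is collapsed, any two of them meet at a single point. Their algebraic intersection numbers are not all zero, so two of them, $\alpha$ and $\beta$, cross exactly once up to isotopy.

Let $i$ denote the geometric intersection number on the double of $S$. Since $\cv$ is geodesic, every closed curve $\delta$ has a representative which crosses $\cv$ exactly $i(\cv,\delta)$ times. As $\alpha\subset\cv$, we get $i(\alpha,\delta)\leq i(\cv,\delta)$. By Bonahon \cite{Bon}, the length function of any hyperbolic metric on a closed surface is a pointwise limit of positive multiples of functions $i(\cdot,\delta)$. Hence $\ell_Y(\alpha)\leq\ell_Y(\cv)$ for every $Y$, and the same holds for $\beta$.

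Take Fenchel--Nielsen coordinates $(l,\tau)$ along $\alpha$, in which the area form is $\mathrm{d}l\d\tau$. With a suitable origin for $\tau$, we have $\cosh(\ell_Y(\beta)/2)=\cosh(\tau/2)\cosh(d/2)$, where $d$ is the distance between the two sides of $\alpha$ in $S\setminus\alpha$. Our set is therefore contained in $\{l\leq L,\ |\tau|\leq L\}$.
\end{proof}

\subsection{Products and sums}

Put $\Lambda(u):=1+|\log u|$. The exponent $C$ below may increase from one occurrence to the next. We call a function $\omega$ on $(0,\infty)$ \emph{tame} if it vanishes on $(0,1)$ and, for some polynomial $p$,
\[
\omega(u)=p(\log u)+\cO\Big(\frac{\Lambda(u)^C}{1+u}\Big).
\]
This estimate is automatic for $u<1$. If $w$ is an elementary weight and $u=\cosh(x/2)$, then $w(x)\d x=\omega(u)\d u$ with $\omega$ tame, since $\omega=2w(x)/\sinh(x/2)$ and $x=2\log(2u)+\cO(u^{-2})$.

\begin{lem}\label{l:tame}
Let $\omega_1,\omega_2$ be tame, and consider the measure $\omega_1(u)\omega_2(v)\d u\d v$.
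\begin{enumerate}
\item[(a)] Its image under $(u,v)\mapsto uv$ has a tame density.
\item[(b)] For $a\geq b\geq1$, its image under $(u,v)\mapsto y=au+bv$ has a density which vanishes for $y<a$, and for $y\geq a$ equals
\[
\frac y{ab}\,Q\Big(\log\frac ya,\log\frac yb\Big)+\cO\Big(\frac{\Lambda(y)^C}b\Big).
\]
The polynomial $Q$ and the constants do not depend on $a$ and $b$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Friedman's convolution argument \cite{Fri}. For $t\geq0$, write $\omega_i(e^t)=p_i(t)+\rho_i(t)$ with $\rho_i(t)=\cO((1+t)^Ce^{-t})$. The density at $e^t$ is the convolution $(p_1+\rho_1)*(p_2+\rho_2)$, taken over $[0,t]$. Here $p_1*p_2$ is a polynomial and $\rho_1*\rho_2=\cO((1+t)^Ce^{-t})$. The term $p_1*\rho_2$ differs from the polynomial $\int_0^\infty p_1(t-s)\rho_2(s)\d s$ by $\cO((1+t)^Ce^{-t})$, and the last term is similar.

In (b), the density is
\[
\frac y{ab}\int_0^1\omega_1\Big(\frac{sy}a\Big)\,\omega_2\Big(\frac{(1-s)y}b\Big)\d s .
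\]
Replacing $\omega_i$ by $p_i\circ\log$ gives the main term. For $R\geq1$, splitting the interval at $1/(2R)$ and $1/2$ shows that
\[
\int_0^1\frac{\Lambda(s)^C\Lambda(1-s)^C}{1+Rs}\d s=\cO\Big(\frac{\Lambda(R)^{C+1}}R\Big).
\]
Taking $R=y/a$ and $R=y/b$, we find that the error is $\cO\big(\frac y{ab}\cdot\frac{a+b}y\,\Lambda(y)^C\big)$, as claimed.
\end{proof}

\subsection{Proof of Theorem~\ref{t:FR}}

All constants now depend only on $k$.

\emph{Step 1: the form of $\mu_k^\T$.} We start from \eqref{e:coeff}. The geodesics of type $\T$ which span $Z$ are the images of $\cv$ under the orientation-preserving, $\pi_1$-injective embeddings $S\to Z$ for which each component of $\partial Z$ is parallel to a boundary curve of $S$. Each geodesic arises from the same number of isotopy classes of embeddings, namely the order of the finite group of mapping classes of $S$ fixing $\cv$. These embeddings form $\cO(1)$ orbits under the mapping class group of $Z$.

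We unfold each orbit as in \eqref{e:pieces}. This gives an integral of $F(\ell_Y(\cv))$ over the Teichm\"uller space of $S$, with free boundary lengths. By (V3), the curves parallel to $\partial Z$ carry a combination of products of elementary weights. So do the curves bounding a component of $Z\setminus S$ with $\chi\geq1$, by (V1) and because of the twist factors $x_i$. Two curves joined by an annulus carry $x_i\,\delta(x_i-x_{i'})$.

Thus $\mu_k^\T$ is a linear combination, with bounded coefficients, of the images under $Y\mapsto\ell_Y(\cv)$ of finitely many measures, which depend only on $k$. They have the forms
\[
\text{(i) }w(x)\d x\d Y,\qquad\text{(ii) }w(x_{i''})\,x_i\,\delta(x_i-x_{i'})\d\x,\qquad\text{(iii) }w_1(x_1)w_2(x_2)w_3(x_3)\d\x,
\]
with elementary weights. Form (i) is for the torus, $\mathrm{d}Y$ being the Weil--Petersson area. The other two are for the pair of pants, with $\{i,i',i''\}=\{1,2,3\}$.

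\emph{Step 2: the terms with no principal part.} Elementary weights are $\cO((1+x)^Ce^{x/2})$. In both cases of Lemma~\ref{l:dicho}, each boundary length is at most $\ell_Y(\cv)$. So the total variation of (ii) on $\{\ell_Y(\cv)\leq L\}$ is $\cO((1+L)^Ce^{L/2})$. The same is true of (i), by Lemma~\ref{l:torus}. It is also true of (iii) in the first case of Lemma~\ref{l:dicho}, where $|\x|\leq L$.

\emph{Step 3: the remaining terms.} We are left with a measure $\prod_i\omega_i(u_i)\d u_i$, with $\omega_i$ tame, and with $y:=\cosh(\ell_Y(\cv)/2)$ given by \eqref{e:eight}. We claim that the density of $y$ is
\begin{equation}\label{e:D}
D(y)=y\,P(\log y)+\cO(\Lambda(y)^C)\qquad(y\geq1),
\end{equation}
uniformly in $j$, for a polynomial $P$ of bounded degree and coefficients. The density of $\ell$ is then $\frac12\sinh(\ell/2)D(\cosh(\ell/2))=p(\ell)e^\ell+\cO((1+\ell)^Ce^{\ell/2})$, which proves the theorem.

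If $j=1$, then $y=2u_1u_2+u_3$, and \eqref{e:D} follows from parts (a) and (b) of Lemma~\ref{l:tame}.

If $j\geq2$, fix $u_2$ and put $a:=U_j(u_2)$ and $b:=U_{j-1}(u_2)$, so that $a\geq b\geq u_2$. We apply Lemma~\ref{l:tame}(b) to $(u_1,u_3)$, and integrate against $\omega_2(u_2)\d u_2$ over $\{a\leq y\}$. The error term contributes $\cO(\Lambda(y)^C\int_1^y\mathrm{d}u_2/u_2)$, which is admissible.

We expand the main term in the functions $y(\log y)^m$. Each coefficient is the integral over $\{a\leq y\}$ of a function of $u_2$ alone, of size $\cO(\Lambda(a)^C/(ab))$. The $j\geq2$ roots of $U_j$ lie in $(-1,1)$, so $\mathrm{d}a/a\geq\mathrm{d}u_2/u_2\geq\mathrm{d}u_2/b$. The integral of the same function over $\{a>y\}$ is therefore
\[
\cO\Big(\int_y^\infty\frac{\Lambda(a)^C}{a^2}\d a\Big)=\cO\Big(\frac{\Lambda(y)^C}y\Big).
\]
So extending the integrals to all $u_2>1$ changes $D(y)$ by $\cO(\Lambda(y)^C)$. Taking $y=1$ shows that the extended integrals are bounded uniformly in $j$. This proves \eqref{e:D}. \qed

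\end{document}
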